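# Quasi-isometries of Arithmetic Groups in Positive Characteristic: the Rigidity Theorem in Global Rank One

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasi-isometry of an $S$-arithmetic subgroup of an absolutely almost simple group of rank one over a global function field lies at bounded distance from a commensuration, provided $|S|\ge2$. This covers arithmetic lattices on products of trees, such as $\mathrm{SL}_2(\mathbb F_q[t,t^{-1}])$, and completes the proof of quasi-isometric rigidity for finitely generated non-uniform $S$-arithmetic lattices over function fields.

The proof rests on the metric form of reduction theory due to Bux, Gramlich, and Witzel. It makes each cusp visible in every factor of the building, so that the topologies of two places can be played off against each other.

---

Fix a global function field $K$, a finite non-empty set $S$ of places, and a connected, non-commutative, absolutely almost simple, $K$-isotropic $K$-group $\mathcal G$, realized as a matrix group. The group $\Gamma:=\mathcal G(\mathcal O_S)$ acts as a non-uniform lattice on the product $X=\prod_{v\in S}X_v$ of the Bruhat–Tits buildings of the groups $\mathcal G(K_v)$. It is finitely generated exactly when $d:=\dim X\ge2$; see [BGW].

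Our question is how much of $\Gamma$ its word metric remembers. Let $\operatorname{QI}(\Gamma)$ be the group of self-quasi-isometries of $\Gamma$ modulo bounded distance. A *commensuration* is an isomorphism between two subgroups of finite index. Identifying commensurations that agree on a subgroup of finite index, one obtains a group $\operatorname{Comm}(\Gamma)$, which maps to $\operatorname{QI}(\Gamma)$.

**Rigidity Theorem.** *If $\mathcal G$ has $K$-rank one and $|S|\ge2$, then $\operatorname{Comm}(\Gamma)\to\operatorname{QI}(\Gamma)$ is an isomorphism.*

**Corollary A.** *Under the same hypotheses, every finitely generated group quasi-isometric to $\Gamma$ has a subgroup of finite index that maps with finite kernel onto a subgroup of finite index in $\Gamma$.*

**Corollary B.** *For $|S|\ge 2$,*
$$\operatorname{QI}(\mathrm{SL}_2(\mathcal O_S))\cong \mathrm{PGL}_2(K)\rtimes\operatorname{Aut}(K,S),$$
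*where $\operatorname{Aut}(K,S)$ consists of the field automorphisms preserving $S$.*

Theorems of this kind began in 1995 with Schwartz's work on lattices in real groups of rank one [Sc1]. Farb and Schwartz [FS], Schwartz [Sc2], and Eskin [Es] treated real groups of higher rank; see [Fa] for the complete statement and [Dr] for Druţu's proof by asymptotic cones. Taback [Ta] handled $\mathrm{PSL}_2(\mathbb Z[1/p])$, and Wortman [W1, W2] finished the case of number fields.

Over function fields, when all local ranks are at least two, Wortman [W1] showed that quasi-isometries of $\Gamma$ come from automorphisms of $X$. In his appendix to the paper of Einsiedler and Mohammadi [EM], he concluded that they are commensurations. This approach depends on the rigidity of buildings of dimension at least two, which trees lack. As far as we know, no case in which $X$ is a product of trees had been settled. That case is the main new content here.

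If $\Gamma$ is finitely generated and some local rank equals one, the hypotheses of the Rigidity Theorem hold. Together with the result of [W1, EM] just quoted, we therefore obtain:

**Corollary C.** *Whenever $\mathcal G$ is $K$-isotropic and $\Gamma$ is finitely generated, $\operatorname{QI}(\Gamma)\cong\operatorname{Comm}(\Gamma)$.*

From [BGW] we take the translation of Harder's volume invariants into Busemann functions in general position, the resulting height function, and the method of estimating the quotient. In global rank one, the horoball picture appears already in [BW]. Following a quasi-isometry along generic flats is the strategy of [Es], [Dr], and [W1], where close relatives of Proposition 6.2 can be found. We prove that proposition in full, using the work of Kleiner and Leeb [KL], because we need it with tree factors and uniform constants. Studying the induced permutation of the cusps is Schwartz's idea.

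A central isogeny has finite kernel and preserves $S$-arithmeticity [Ma, I.3.2.9]. As our groups are residually finite, it changes $\Gamma$ only up to isomorphism of subgroups of finite index. From now on, $\mathcal G$ is simply connected of $K$-rank one, and $|S|\ge2$.

## 1. Reduction theory in global rank one

Put $G_v:=\mathcal G(K_v)$ and $G:=\prod_{v\in S}G_v$. Let $\Delta$ be the set of proper $K$-parabolic subgroups, which we call *cusps*. For $\xi\in\Delta$, write $\mathcal P_\xi$ for the parabolic and $\mathcal U_\xi$ for its unipotent radical. Distinct cusps are opposite, and $\mathcal U_\xi(K)$ acts simply transitively on $\Delta\setminus\{\xi\}$. Put
$$U_\xi:=\prod_{v\in S}\mathcal U_\xi(K_v),\qquad \Lambda_\xi:=\Gamma\cap\mathcal U_\xi(K).$$
Let $\bar G$ be $\mathcal G(K)$ modulo its center, and let $\bar G^+$ be the subgroup generated by the $\mathcal U_\xi(K)$. Let $\Gamma^+$ be the intersection of $\bar G^+$ with the image of $\Gamma$. We use the following standard results.

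- **(A1)** Orbit maps $\Gamma\to X$ are quasi-isometric embeddings [LMR].
- **(A2)** The group $\Gamma$ projects densely to each $G_v$, by strong approximation [Ma, II.6.8].
- **(A3)** The group $\Lambda_\xi$ is cocompact in $U_\xi$ and dense in each $\mathcal U_\xi(K_v)$. The group $\mathcal U_\xi(K)$ is dense in $U_\xi$. These facts follow from the case of the additive group, since $\mathcal U_\xi$ is $K$-split. Cocompactness also holds for a single place.
- **(A4)** The group $\bar G$ acts faithfully on $\Delta$, by Tits' simplicity theorem [Ma, I.1.5.6]. Since the Zariski topology is noetherian, some finite set $\Xi\subset\Delta$ has trivial pointwise stabilizer in $\bar G$.
- **(A5)** The group $\Gamma^+$ has finite index in the image of $\Gamma$, by the normal subgroup theorem [Ma, VIII.2.6].

Our Busemann functions increase towards their centers.

**Theorem 1.1** ([BGW, Theorem 1.9 and §12]). *There are a product metric on $X$, a vertex $*$, and Busemann functions $(\beta_\xi)_{\xi\in\Delta}$ with the following properties.*

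1. *$\beta_{\gamma\xi}(\gamma x)=\beta_\xi(x)$ for $\gamma\in\Gamma$.*
2. *The horoballs $B_\xi:=\{\beta_\xi\ge0\}$ are pairwise disjoint and avoid $*$.*
3. *The **height** $h:=\max(0,\sup_\xi\beta_\xi)$ has $\Gamma$-cocompact sublevel sets.*
4. *(General position.) We have $\beta_\xi(x)=\sum_v\beta_{\xi,v}(x_v)$, where each $\beta_{\xi,v}$ is a positive multiple of a Busemann function on $X_v$. Its center $\xi_v$ has stabilizer $\mathcal P_\xi(K_v)$, and $\xi\mapsto\xi_v$ is $\mathcal G(K)$-equivariant.*
5. *There is $\kappa>0$ such that, for each $\xi$, the Haar volume of the stabilizer of $x\in G*$ in $U_\xi$ is a constant multiple of $e^{\kappa\beta_\xi(x)}$.*

In rank one the chambers of the rational building are its vertices. Thus (2) follows from the definition of a reduction datum, once a large constant is subtracted from all $\beta_\xi$. Part (4) is Proposition 12.2 of [BGW] and its proof, and (5) is how the functions are defined there. We put $X_0:=h^{-1}(0)$.

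**Observation 1.2.** *We have $h(x)=\operatorname{dist}(x,X_0)$. A bounded set meets only finitely many $B_\xi$. There are finitely many $\Gamma$-orbits of cusps, and the stabilizer of $\xi$ in $\Gamma$ acts cocompactly on $\partial B_\xi$.*

*Proof.* The function $h$ is $1$-Lipschitz, and descending from $x\in B_\xi$ along a gradient line reaches $\partial B_\xi\subset X_0$ at time $h(x)$. A horoball meeting a given ball contains a vertex of a slightly larger ball, and disjoint horoballs contain different vertices. The last two claims follow from this local finiteness and the cocompactness of $X_0$. ∎

Let $\mathcal K=\prod_v\mathcal K_v$ be the stabilizer of $*$ in $G$. Normalize the Haar measure by $\mu(\mathcal K)=1$.

**Lemma 1.3.** *The set $\{\Gamma g : h(g*)\ge t\}\subset\Gamma\backslash G$ has measure $O(e^{-\kappa t})$.*

*Proof.* We argue as in [BGW, §13]. The $\Gamma$-orbit of $x\in G*$ contributes $1/|\Gamma_x|$. Choose representatives $\xi$ for the orbits of cusps, and for each a gradient ray $c_\xi$ starting on $\partial B_\xi$. Distances between asymptotic rays do not increase. So, by Observation 1.2, a point of height in $[n,n+1)$, with $n\ge1$, is $\Gamma$-equivalent to a point at bounded distance from some $c_\xi(n)$. Hence boundedly many orbits of vertices have height in $[n,n+1)$.

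If $V$ is the stabilizer of $x$ in $U_\xi$, then
$$|\Gamma_x|\ge|\Lambda_\xi\cap V|\ge \operatorname{vol}(V)/\operatorname{vol}(\Lambda_\xi\backslash U_\xi).$$
Apply Theorem 1.1(5) and sum over $n$. ∎

By (A1), we may replace $\Gamma$ by $X_0$ with the metric restricted from $X$. An *$L$-quasi-isometry* is one for which all constants, including those of a quasi-inverse, are at most $L$. We extend an $L$-quasi-isometry $\phi$ of $X_0$ to $X$ by first moving each point to a nearest point of $X_0$. Then
$$
L^{-1}\operatorname{dist}(x,y)-e(x,y)\le\operatorname{dist}(\phi x,\phi y)\le L\operatorname{dist}(x,y)+e(x,y),\tag{1}
$$
where $e(x,y):=L(1+h(x)+h(y))$. A bound is *uniform* if it depends on $\phi$ only through $L$.

## 2. The argument in the simplest example

This section is motivation only. Take $\Gamma=\mathrm{SL}_2(\mathbb F_q[t,t^{-1}])$. Then $X$ is a product of two trees, belonging to the places $0$ and $\infty$, and $\Delta=\mathbb P^1(K)$. Suppose a quasi-isometry preserves the two factors and permutes the horoballs. After normalization, it gives a bijection $f$ of $K$ that is continuous for both places. We want $f$ to be affine.

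In characteristic zero, Schwartz and Taback deduce this from an action rigidity theorem for the stabilizer of one cusp. Here that stabilizer is virtually a lamplighter group, for which the corresponding statement fails [DLMM]. For instance, the bijection
$$x=\sum x_it^i\longmapsto x+x_0x_1t^2$$
of $\mathbb F_q[t,t^{-1}]$ is bilipschitz for both places but is not affine.

We therefore use all of $K$. Reduction theory will show that, for fixed $y$, the difference $f(x+y)-f(x)$ takes finitely many values on $\mathcal O_S$. Since $\mathcal O_S$ is dense at each single place, it takes finitely many values on $K$. It is then locally constant for both places. Unlike $\mathcal O_S$, the field $K$ is dense in the product of the two completions, and this forces the difference to be constant.

Sections 3 and 4 concern flats in buildings. In Sections 5 and 6 we use the height to split a quasi-isometry into a product. Section 7 produces the permutation of the cusps, and Section 8 carries out the argument just sketched. The last two sections derive the Rigidity Theorem and Corollaries A and B.

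## 3. Some facts about apartments

We use complete apartment systems, so apartments are the flats of maximal dimension. The spherical Weyl group of $X$ is $W=\prod_vW_v$, with each $W_v$ irreducible. A hyperplane in an apartment is *singular* if it is parallel to a reflection hyperplane of $W$. We need the following from Kleiner and Leeb.

- **(K1)** An asymptotic cone $Y=\prod_vY_v$ of $X$ is a euclidean building with spherical Weyl group $W$. The intersection of two apartments is cut out in either one by finitely many half-spaces with singular boundary [KL, §§4.4, 4.6, 5.2].
- **(K2)** Two distinct germs of half-apartments at a point of $Y$ that have the same boundary form the germ of an apartment. This is the corresponding fact about roots in the spherical building of directions [KL, §§3, 4.4].
- **(K3)** The image of a bilipschitz embedding $\mathbb R^d\to Y$ lies in a finite union of apartments [KL, §7.2].
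- **(K4)** If $\dim X_v\ge2$, every $L$-quasi-isometry $X_v\to X_w$ is uniformly close to a homothety [KL, Theorem 1.1.3].

**Observation 3.1.** *Every bounded subset of an apartment $F$ of $Y$ lies in an ultralimit of apartments of $X$.*

*Proof.* Any two points of $F$ lie in such an ultralimit. By (K1), it contains the intersection of all singular half-spaces of $F$ containing the two points. Take them far out in opposite regular directions. ∎

**Observation 3.2.** *Two $L$-quasi-isometries between tree factors that agree at infinity are uniformly close. Two homotheties between factors that agree at infinity are equal.*

*Proof.* Every vertex of a thick tree is the center of an ideal triangle, and quasi-isometries preserve centers up to uniform error. A self-homothety that is trivial at infinity preserves every apartment. By thickness it preserves every wall, and hence every vertex. ∎

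**Lemma 3.3.** *Let $F,F'$ be apartments of $X$ or of a factor of $X$. If the closed ball of radius $s$ about $z$ in $F$ lies in the open $s$-neighborhood of $F'$, then $z\in F'$.*

*Proof.* Otherwise, the boundary sphere of the ball contracts in the complement of $z$: move it along shortest geodesics into $F'$ and contract it there. The retraction onto $F$ centered at a chamber containing $z$ sends no other point to $z$. So the sphere would contract in $F\setminus\{z\}$, which is absurd. ∎

**Lemma 3.4.** *Let $\psi\colon\mathbb R^d\to Y$ be a bilipschitz embedding. Outside a closed set of Hausdorff dimension at most $d-2$, its image coincides locally with an apartment.*

*Proof.* By (K3), the image lies in a finite union $Z$ of apartments $F_i$. In each $F_i$, choose a finite family $\mathcal H_i$ of singular hyperplanes that suffices to cut out all $F_i\cap F_j$. Discard all intersections of two distinct members of the same family, and let $z$ be a remaining point of the image.

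For $z\in F_i\cap F_j$, the germ of $F_i\cap F_j$ at $z$ is the whole germ of $F_i$, a half-space, or a hyperplane. In the last two cases, $\mathcal H_i$ and $\mathcal H_j$ each have exactly one member through $z$, and these have the same germ. Hence, near $z$, the set $Z$ is either a single apartment or a finite union of half-balls meeting exactly in a common $(d-1)$-disk.

The image of $\psi$ is a closed subset and a $d$-manifold. By invariance of domain, it fills out the apartment near $z$ in the first case. In the second case, it contains or avoids each open half-ball, and so consists of exactly two closed half-balls. Now (K2) applies. ∎

## 4. Branching flats

Let $E=\prod_vE_v$ be the euclidean space on which the apartments are modeled. A *tripod* is a union of three rays with a common origin. We say that $E$ *branches* in a metric space $E^+\supset E$ if, for every singular hyperplane $H\subset E$, it lies in a subspace $E_H\cong H\times\text{tripod}$ with branch locus $H$.

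**Proposition 4.1.** *Suppose that $E$ branches in $E^+$, and let $\psi\colon E^+\to Y$ be an $L$-bilipschitz embedding. Then $\psi(E)$ is an apartment. Moreover, there are a permutation $\pi$ of $S$ with $\dim X_{\pi v}=\dim X_v$ and $L$-bilipschitz embeddings $\psi_v\colon E_v\to Y_{\pi v}$ such that $\psi(a)_{\pi v}=\psi_v(a_v)$ for all $a\in E$.*

*Proof.* Let $\Omega\subset E$ be the complement of the preimage of the exceptional set in Lemma 3.4. For $a\in\Omega$, the cone from $a$ over $E\setminus\Omega$ has measure zero. So $[a,b]\subset\Omega$ for almost every $b$. In particular, $\Omega$ is open, dense, and connected.

Fix $a\in\Omega$ and an apartment $F$ that agrees with $\psi(E)$ near $\psi(a)$. Let $H$ be a singular hyperplane through $a$. We claim that, near $a$, it maps into the union of the singular hyperplanes of $F$ through $\psi(a)$.

By (K3), $\psi(E_H)\cup F$ lies in a finite union $Z$ of apartments. Let $z\in F$ be close to $\psi(a)$ and on none of those hyperplanes. By (K1), each apartment of $Z$ either avoids $z$ or agrees with $F$ near $z$. Thus $Z$ is a $d$-manifold near $z$. By invariance of domain, no neighborhood in $E_H$ of a point of $H$ embeds in a $d$-manifold. So $z\notin\psi(H)$, as claimed.

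Consequently, $\psi^{-1}$ takes each germ of an open Weyl chamber at $\psi(a)$ into an open Weyl chamber at $a$. Every chamber at $a$ is reached, because $\psi$ is open near $a$ as a map to $F$. Both sides have $|W|$ chambers, so this correspondence is bijective. It follows that $\psi$ matches the germs of closed chambers, and hence their intersections. It thus induces an isomorphism of spherical Coxeter complexes. Such an isomorphism is realized by an isometry $\iota\colon(E,a)\to(F,\psi(a))$, which takes singular hyperplanes to singular hyperplanes and permutes the irreducible factors.

Choose a root system of linear forms on $E$ with Weyl group $W$, taking $a$ as origin. Let $V\subset\Omega$ be a small open box about $a$ in the coordinates given by the simple roots. The preceding argument applies at every point of $V$. So, for each root $\rho$, every slice $V\cap\{\rho=s\}$ maps onto an open piece of a singular hyperplane. The direction of that hyperplane varies continuously with $s$ in a finite set, and is therefore constant. Hence
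$$\rho\circ\iota^{-1}\circ\psi=\psi_\rho\circ\rho\quad\text{on }V$$
for continuous functions $\psi_\rho$ vanishing at $0$. In particular, $\psi|_V$ is a product of maps of the factors, up to a permutation.

If $\rho,\sigma$ are adjacent simple roots, then $\rho+\sigma$ is a root, and
$$\psi_{\rho+\sigma}(s+t)=\psi_\rho(s)+\psi_\sigma(t).$$
So these three functions agree and are linear near $0$. Since each $W_v$ is irreducible, the factor map on $E_v$ is locally a homothety whenever $\dim E_v\ge2$.

The permutation $\pi$ and the ratios $\lambda_v$ of these homotheties are locally constant, hence constant on $\Omega$. Following a segment $[a,b]\subset\Omega$, we get
$$\operatorname{dist}(\psi(a)_{\pi v},\psi(b)_{\pi v})\le L\operatorname{dist}(a_v,b_v).$$
If $\dim E_v\ge2$, the left side equals $\lambda_v\operatorname{dist}(a_v,b_v)$, because local geodesics in a CAT(0) space are geodesics. By density, both statements hold for all $a,b\in E$. This gives the maps $\psi_v$. Each is a homothety onto its image or a bilipschitz embedding of a line in a real tree. In both cases the image is an apartment. ∎

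## 5. Tame flats

Fix an apartment $A=\prod_vA_v$ of $X$ through $*$. By thickness, each wall $H$ of $A$ bounds a half-apartment that forms, together with $A$, a convex copy of $H\times\text{tripod}$. Choose one for each wall, and let $A^+$ be the union of $A$ and these half-apartments. Within distance $n$ of $*$, the set $A^+$ meets $O(n^{d+1})$ chambers.

Call $g\in G$ *$M$-tame* if
$$h(ga)\le M+\sqrt{\operatorname{dist}(a,*)}\qquad\text{for all }a\in A^+,$$
and *tame* if this holds for some $M$. The $M$-tame elements form a closed, left $\Gamma$-invariant set.

**Lemma 5.1.** *Almost every $g\in G$ is tame. For each $t$ there is $M$ such that, whenever $h(g*)\le t$,*
$$\mu\{k\in\mathcal K: gk\text{ is not }M\text{-tame}\}<1/4 .$$

*Proof.* Cover $A^+$ by balls of a fixed radius about points $g_i*$, with $O(n^{d+1})$ of the distances $d_i:=\operatorname{dist}(g_i*,*)$ at most $n$. If $g$ is not $M$-tame, then $h(gg_i*)\ge M+\sqrt{d_i}-c$ for some $i$, where $c$ is a constant. Right translations preserve the measure on $\Gamma\backslash G$. By Lemma 1.3, the set of such $\Gamma g$ has measure
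$$O\Bigl(\sum_i e^{-\kappa(M+\sqrt{d_i})}\Bigr)=O(e^{-\kappa M}).$$
This gives the first claim. For the second, the map $k\mapsto\Gamma gk$ has fibers of size $|\Gamma_{g*}|$, which is bounded in terms of $t$ by Theorem 1.1(3). ∎

Let $A^v\subset A$ consist of the points that differ from $*$ only in the coordinate $v$. Write $A(R)$ and $A^v(R)$ for the closed balls of radius $R$ about $*$ in these sets, and $\operatorname{dist}_v$ for the distance between $v$-coordinates. Below, $o(R)$ denotes a quantity bounded by $\varepsilon(R)R$, where $\varepsilon(R)\to0$ as $R\to\infty$ and the function $\varepsilon$ depends only on $L$ and $M$.

**Proposition 5.2.** *Let $\phi$ be an $L$-quasi-isometry of $X_0$, let $g$ be $M$-tame, and put $p:=\phi(g*)$. There are a permutation $\pi=\pi(g)$ of $S$ and apartments $F_v(g)\subset X_{\pi v}$ such that:*

1. *$\operatorname{dist}(p_{\pi v},F_v(g))\le D$, where $D$ depends only on $L$ and $M$.*
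2. *For $a\in A^v(R)$, the point $\phi(ga)_{\pi v}$ is within $o(R)$ of $F_v(g)$, and $\operatorname{dist}_w(\phi(ga),p)=o(R)$ for $w\ne\pi v$.*
3. *Each point of $F_v(g)$ within $R$ of $p_{\pi v}$ is within $o(R)$ of $\phi(ga)_{\pi v}$ for some $a\in A^v(32L^2R)$.*

*The permutation $\pi(g)$ preserves the dimensions of the factors and is locally constant on the set of $M$-tame elements.*

*Proof.* We first work at one scale. We claim that for each $R$ there are an apartment $F_R$ and a dimension-preserving permutation $\pi_R$ with these properties:

- (a) The set $\phi(gA(R))$ lies within $o(R)$ of $F_R$, and $F_R\cap\operatorname{Ball}(p,R/L)$ lies within $o(R)$ of $\phi(gA(R))$.
- (b) For $a,b\in A(R)$ and $v\in S$,
$$L^{-1}\operatorname{dist}_v(a,b)-o(R)\le \operatorname{dist}_{\pi_Rv}(\phi(ga),\phi(gb))\le L\operatorname{dist}_v(a,b)+o(R).$$

Otherwise there are $\varepsilon>0$ and sequences $\phi_n$, $g_n$, and $R_n\to\infty$ for which no choice achieves error $\varepsilon R_n$. Rescale by $1/R_n$ and pass to ultralimits based at $*$ and $\phi_n(g_n*)$. The limit $E$ of $A$ branches in the limit $E^+$ of $A^+$, since every singular hyperplane is a limit of walls. By tameness and inequality (1), the maps $\phi_ng_n$ induce an $L$-bilipschitz embedding $\psi\colon E^+\to Y$.

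Proposition 4.1 supplies a permutation. Observation 3.1 supplies apartments of $X$ whose limit contains the ball of radius $L$ about the base point in $\psi(E)$. These choices achieve error $\varepsilon R_n$ for almost all $n$ in the sense of the ultrafilter. This contradiction proves the claim.

Now we compare scales. Take $a\in A^v$ at distance $R$ from $*$. For large $R$ and $R\le R'\le2R$, property (b) shows that $\pi_{R'}v$ is the coordinate in which $\phi(ga)$ is farthest from $p$. So $\pi_R$ is a fixed permutation $\pi$ for $R\ge R_0(L,M)$. It is determined by $g|_{A(R_0)}$, which gives local constancy.

By (a), $F_R\cap\operatorname{Ball}(p,R/L)$ lies within $o(R)$ of $F_{2R}$. For large $R$, Lemma 3.3 yields
$$F_R\cap\operatorname{Ball}(p,R/2L)\subset F_{2R}.$$
Choose $n_0=n_0(L,M)$ large and $p_0\in F_{2^{n_0}}$ with $\operatorname{dist}(p,p_0)\le 2^{n_0}/12L$. For $n\ge n_0$, the balls of radius $2^n/3L$ about $p_0$ in $F_{2^n}$ are then nested. Their union is an apartment $F$, which agrees with $F_{2^n}$ inside $\operatorname{Ball}(p,2^n/4L)$.

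Let $F_v(g)$ be the factor of $F$ in $X_{\pi v}$. Part (1) holds because $p_0\in F$. Using (a) at a scale $2^n\in[8L^2R,16L^2R)$, we see that $\phi(gA(R))$ lies within $o(R)$ of $F$, and that $F\cap\operatorname{Ball}(p,R)$ lies within $o(R)$ of $\phi(gA(16L^2R))$. Together with (b), this gives (2).

For (3), complete the given point to a point of $F$ using the other coordinates of $p_0$. For large $R$ it lies in $\operatorname{Ball}(p,2R)$, so it is within $o(R)$ of some $\phi(ga)$ with $a\in A(32L^2R)$. By (b), projecting $a$ to $A^v$ changes $\phi(ga)_{\pi v}$ by $o(R)$. ∎

**Lemma 5.3.** *For fixed $\phi$, the permutation $\pi(g)$ is the same for almost all $g$.*

*Proof.* Fix $v$. The function $g\mapsto\pi(g)v$ is measurable by Proposition 5.2. Let $c$ be a ray from $*$ in $A^v$. By inequality (1) and Proposition 5.2(2), $\pi(g)v$ is the only coordinate in which $\phi(gc(t))$ moves away from $p$ at a linear rate.

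Suppose that $q\in G$ fixes the endpoint of $c$ and that $g$ and $gq$ are tame. The rays $gc$ and $gqc$ stay at bounded distance, so their images diverge sublinearly. Thus $\pi(gq)v=\pi(g)v$.

As $c$ varies, such elements $q$ generate $G$: they include all $G_w$ with $w\neq v$ and two opposite minimal parabolic subgroups of $G_v$. So our function is invariant almost everywhere under each right translation. By Fubini's theorem it is essentially constant. ∎

We write $\pi$ for this permutation, and call $g$ *$M$-good* if it is $M$-tame and $\pi(g)=\pi$.

## 6. Splitting

**Lemma 6.1.** *Let $x,y\in G*$ have height at most $t$ and satisfy $x_v=y_v$. Then $\operatorname{dist}_{\pi v}(\phi x,\phi y)$ is bounded in terms of $L$ and $t$.*

*Proof.* Fix $j\in\mathcal K_v$ such that $A_v$ and $jA_v$ have disjoint boundaries at infinity. This only excludes finitely many cosets of proper parabolic subgroups, which are null sets. The convex function $\operatorname{dist}(\cdot,jA_v)$ on $A_v$ then has bounded sublevel sets, so it grows at least linearly.

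Write $x=g*$ and $y=g'*$ with $g_v=g'_v$, and take $M$ from Lemma 5.1. After multiplying $g$ and $g'$ on the right by a common element of $\mathcal K$, we may assume that $g$, $gj$, $g'$, and $g'j$ are all $M$-good.

For $a\in A^v$, the distance between $ga$ and $g'a$ equals $\operatorname{dist}(x,y)$. By inequality (1) and Proposition 5.2(2) and (3), the ball of radius $R$ about any fixed point of $F_v(g)$ lies within a distance of $F_v(g')$ that is sublinear in $R$. Lemma 3.3 gives $F_v(g)=F_v(g')$. Likewise $F_v(gj)=F_v(g'j)$. By Proposition 5.2(1), the point $z:=\phi(y)_{\pi v}$ is therefore within $D$ of both $F_v(g)$ and $F_v(gj)$.

Put $p:=\phi(x)$ and $R:=\operatorname{dist}(z,p_{\pi v})+D$. By Proposition 5.2(3), there are $a,b\in A^v(32L^2R)$ such that $\phi(ga)_{\pi v}$ and $\phi(gjb)_{\pi v}$ are within $o(R)$ of $z$. By Proposition 5.2(2), the other coordinates of $\phi(ga)$ and $\phi(gjb)$ are within $o(R)$ of those of $p$.

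Inequality (1) now gives $\operatorname{dist}(a,jb)=o(R)$. By the choice of $j$, we get $\operatorname{dist}(a,*)=o(R)$, and so $\operatorname{dist}(\phi(ga),p)=o(R)$. Hence $R=o(R)$, which bounds $R$ in terms of $L$ and $M$. ∎

A *product map* is a map $\Phi\colon X\to X$ of the form $\Phi(x)_{\pi v}=\phi_v(x_v)$ for a permutation $\pi$ of $S$.

**Proposition 6.2.** *Every $L$-quasi-isometry $\phi$ of $X_0$ is uniformly close on $X_0$ to a product map $\Phi$ whose factors $\phi_v\colon X_v\to X_{\pi v}$ are quasi-isometries with uniform constants. The factors of dimension at least two can be taken to be homotheties. The class of $\phi$ determines $\Phi$ up to bounded distance.*

*Proof.* By (A2), $\Gamma*_v=G_v*_v$. So there is $c$ such that each $z\in X_v$ is within $c$ of some $\gamma_z*_v$ with $\gamma_z\in\Gamma$. Put $\phi_v(z):=\phi(\gamma_z*)_{\pi v}$.

Suppose $\gamma,\gamma'\in\Gamma$ satisfy $\operatorname{dist}_v(\gamma*,\gamma'*)\le2c+1$. Replace the $v$-coordinate of $\gamma*$ by that of $\gamma'*$. The new point lies in $G*$, is within $2c+1$ of $\gamma*$, and so has height at most $2c+1$. By inequality (1) and Lemma 6.1, $\operatorname{dist}_{\pi v}(\phi(\gamma*),\phi(\gamma'*))$ is uniformly bounded. Thus $\phi_v$ is coarsely Lipschitz, and $\Phi$ is close to $\phi$ on $\Gamma*$, with uniform constants.

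Now let $\Psi$ be any coarsely Lipschitz product map that is close to the identity on $\Gamma*$. The stabilizer of $*_v$ in $\Gamma$ is $(S\setminus\{v\})$-arithmetic. By (A3), it has unbounded orbits in each $X_w$ with $w\ne v$. Hence the permutation of $\Psi$ is trivial. As $\Gamma*_v$ is coarsely dense in $X_v$, the map $\Psi$ is close to the identity on all of $X$, with a bound depending only on its constants.

Apply this to the two composites of $\Phi$ with the product map constructed from a quasi-inverse of $\phi$. It shows that the $\phi_v$ are quasi-isometries with uniform constants, and it also gives uniqueness. The claim about homotheties is (K4). ∎

## 7. Cusps

**Lemma 7.1.** *There is a unique permutation $f$ of $\Delta$ such that each $\Phi(B_\xi)$ is at finite Hausdorff distance from $B_{f\xi}$. This distance is uniformly bounded, and $\phi\mapsto f$ defines a homomorphism $\operatorname{QI}(\Gamma)\to\operatorname{Sym}(\Delta)$.*

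*Proof.* The quasi-isometry $\Phi$ coarsely preserves $X_0$. By Observation 1.2, it therefore distorts the height at most linearly. Two points $y,y'$ with $\operatorname{dist}(y,y')<h(y)$ lie in the same horoball. Hence, for a uniform $t$, the convex set $\{\beta_\xi\ge t\}$ maps into a single horoball $B_{f\xi}$. Since $B_\xi$ lies within $t$ of this set, $\Phi(B_\xi)$ lies in a uniform neighborhood of $B_{f\xi}$.

The same holds for a quasi-inverse. No horoball of our family lies in a bounded neighborhood of another, and the claims follow. ∎

General position lets us read off $f$ in any single factor.

**Lemma 7.2.** *For each $\xi$ and $v$, the function $\beta_{f\xi,\pi v}\circ\phi_v$ is bounded on every level set of $\beta_{\xi,v}$. The boundary map of $\phi_v$ takes $\xi_v$ to $(f\xi)_{\pi v}$.*

*Proof.* Fix $s\in\mathbb R$. By Theorem 1.1(4) and $|S|\ge2$, we can fix the coordinates $x_w$ for $w\ne v$ so that $\sum_{w\ne v}\beta_{\xi,w}(x_w)=-s$. Let only $x_v$ vary.

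If $\beta_{\xi,v}(x_v)=s$, then $x\in B_\xi\cap X_0$. So $\Phi(x)$ is close to both $B_{f\xi}$ and $X_0$, and $\beta_{f\xi}(\Phi x)$ is bounded. Only its summand at $\pi v$ varies, which proves the first claim.

In the same way, $\beta_{f\xi,\pi v}\circ\phi_v$ is bounded below on $\{\beta_{\xi,v}\ge s\}$ and tends to infinity along a ray to $\xi_v$. For a tree, the latter statement proves the second claim. For a homothety, the former puts a horoball centered at $\phi_v(\xi_v)$ inside one centered at $(f\xi)_{\pi v}$. In an apartment with both points at infinity, this is an inclusion of half-spaces. So the two centers agree. ∎

## 8. Unipotent radicals

By (A4), we may regard $\bar G$ as a group of permutations of $\Delta$.

**Proposition 8.1.** *For every cusp $\xi$, we have $f\,\mathcal U_\xi(K)f^{-1}=\mathcal U_{f\xi}(K)$. If $\dim X_v\ge2$ and $u\in\mathcal U_\xi(K)$, then $fuf^{-1}$ acts on $X_{\pi v}$ as $\phi_vu\phi_v^{-1}$.*

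*Proof.* Fix $\eta\ne\xi$, and put $\xi':=f\xi$ and $\eta':=f\eta$. Both groups in the first claim act simply transitively on $\Delta\setminus\{\xi'\}$, so one inclusion suffices.

*Case 1: some $X_v$ has dimension at least two.* The homothety $\phi_v$ induces an isomorphism of irreducible Moufang spherical buildings at infinity. Their root groups are defined by the buildings alone and coincide with the algebraic root groups [AB, Chapter 7]. The group $\mathcal U_\xi(K_v)$ is generated by the root groups of the half-apartments having $\xi_v$ in their interior.

Let $u\in\mathcal U_\xi(K)$. By Lemma 7.2 and Observation 3.2, $\phi_vu\phi_v^{-1}$ is an element $u'$ of $\mathcal U_{\xi'}(K_{\pi v})$, and it acts on the centers of the cusps as $fuf^{-1}$. In particular, it takes $\mathcal P_{\eta'}$ to another $K$-parabolic opposite $\mathcal P_{\xi'}$. Some element of $\mathcal U_{\xi'}(K)$ has the same effect on $\mathcal P_{\eta'}$. Since $\mathcal U_{\xi'}(K_{\pi v})$ acts freely on opposite parabolics, $u'$ equals that element. This proves both claims.

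*Case 2: all $X_v$ are trees.* Define a bijection $\tilde f\colon\mathcal U_\xi(K)\to\mathcal U_{\xi'}(K)$ by
$$f(u\eta)=\tilde f(u)\eta'.$$
The map $u\mapsto u\eta_v$ is a homeomorphism from $\mathcal U_\xi(K_v)$ onto $\partial X_v\setminus\{\xi_v\}$, and a quasi-isometry of trees induces a homeomorphism of boundaries. By Lemma 7.2, $\tilde f$ is therefore continuous from the $v$-adic to the $\pi v$-adic topology, for every $v\in S$. The same holds, for fixed $y\in\mathcal U_\xi(K)$, for the map
$$\delta(u):=\tilde f(u)^{-1}\tilde f(uy).$$

We claim that $\delta(\Lambda_\xi)$ is finite. In proving this, all bounds are independent of $u\in\Lambda_\xi$. Such an element preserves every $\beta_{\xi,v}$. By Lemma 7.2, every $\beta_{\xi',w}$ is then bounded on the points $\Phi(u*)$. The group $\mathcal U_{\xi'}(K_w)$ is transitive on each horosphere about $\xi'_w$ in the tree $X_w$, and $\Lambda_{\xi'}$ is cocompact in $U_{\xi'}$. So there is $\lambda_u\in\Lambda_{\xi'}$ such that $\lambda_u\Phi(u*)$ is at bounded distance from $*$.

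Because $u\in\Gamma$, the horoballs of $u\eta$ and $uy\eta$ pass within bounded distance of $u*$. Apply $\lambda_u\Phi$. By Lemma 7.1, the horoballs of $\lambda_u\tilde f(u)\eta'$ and $\lambda_u\tilde f(uy)\eta'$ pass within bounded distance of $*$. Observation 1.2 leaves finitely many possibilities for these two cusps, and hence for the elements $\lambda_u\tilde f(u)$ and $\lambda_u\tilde f(uy)$. The claim follows from
$$\delta(u)=(\lambda_u\tilde f(u))^{-1}(\lambda_u\tilde f(uy)).$$

By (A3), $\Lambda_\xi$ is $v$-adically dense in $\mathcal U_\xi(K)$. So $\delta$ takes finitely many values on all of $\mathcal U_\xi(K)$, and its fibers are $v$-adically open for every $v\in S$. Choose two places $v\ne w$ in $S$. By (A3) again, every non-empty $v$-adically open set meets every non-empty $w$-adically open set. Hence any two non-empty fibers meet, and $\delta$ is constant.

Since $\tilde f(1)=1$, we conclude that $\tilde f(uy)=\tilde f(u)\tilde f(y)$ for all $u$ and $y$. Thus $fuf^{-1}=\tilde f(u)$ on $\Delta$. ∎

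**Corollary 8.2.** *Conjugation by $f$ is an automorphism $\alpha$ of $\bar G^+$. The distance between $\Phi(\gamma x)$ and $\alpha(\gamma)\Phi(x)$ is uniformly bounded for $\gamma\in\bar G^+$ and $x\in X$.*

*Proof.* Proposition 8.1 gives the automorphism, and exact equivariance on the factors of dimension at least two. On a tree factor, $\phi_v\gamma$ and $\alpha(\gamma)\phi_v$ agree on the centers of the cusps by Lemma 7.2. These are dense in $\partial X_v$ by (A3), so Observation 3.2 applies. ∎

## 9. Proof of the Rigidity Theorem

By (A5), we may work with $\Gamma^+$ in place of $\Gamma$. Let $\phi$ be a quasi-isometry of $X_0$, with $\Phi$, $f$, and $\alpha$ as above. Write $\approx$ for uniformly bounded Hausdorff distance. For $\gamma\in\Gamma^+$ and $\xi\in\Delta$, Lemma 7.1 and Corollary 8.2 give
$$\alpha(\gamma)B_{f\xi}\approx\alpha(\gamma)\Phi(B_\xi)\approx\Phi(B_{\gamma\xi})\approx B_{f\gamma\xi}=B_{\alpha(\gamma)f\xi}.$$

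The point $\alpha(\gamma)\Phi(*)$ is close to $\Phi(\gamma*)$, and hence to $\gamma'*$ for some $\gamma'\in\Gamma^+$. The element $s:=\gamma'^{-1}\alpha(\gamma)$ therefore moves $*$ by an amount bounded independently of $\gamma$, and satisfies $sB_\xi\approx B_{s\xi}$ for all $\xi$. By Observation 1.2, there are finitely many possibilities for the restriction of $s$ to the finite set $\Xi$ of (A4). So there are finitely many possibilities for $s$.

Thus $\alpha(\Gamma^+)$ lies in finitely many cosets of $\Gamma^+$, and $\Gamma_1:=\Gamma^+\cap\alpha^{-1}(\Gamma^+)$ has finite index in $\Gamma^+$. By Corollary 8.2, the injective homomorphism $\alpha\colon\Gamma_1\to\Gamma^+$ is at bounded distance from $\phi$. Its image is coarsely dense and so has finite index. This proves that $\operatorname{Comm}(\Gamma)\to\operatorname{QI}(\Gamma)$ is onto.

Injectivity is a well-known general fact. If a commensuration $\theta$ is at bounded distance from the identity, then $\gamma^{-1}\theta(\gamma)$ takes finitely many values. Two elements giving the same value lie in the same coset of the subgroup fixed by $\theta$. That subgroup therefore has finite index. ∎

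## 10. Groups quasi-isometric to $\Gamma$

**Observation 10.1.** *There is a finite set $\Xi'\subset\Delta$ such that the class of $\phi$ in $\operatorname{QI}(\Gamma)$ is determined by $f|_{\Xi'}$.*

*Proof.* Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma^+$, and put $\Xi':=\Xi\cup\bigcup_i\gamma_i\Xi$. If $f$ fixes $\Xi'$ pointwise, then $\alpha(\gamma_i)$ and $\gamma_i$ agree on $\Xi$. So $\alpha$ is the identity on $\Gamma^+$, and the class of $\phi$ is trivial by Corollary 8.2. ∎

*Proof of Corollary A.* Let $H$ be a finitely generated group quasi-isometric to $X_0$. Left multiplication by $\lambda\in H$ induces an $L$-quasi-isometry $\phi_\lambda$ of $X_0$, with $L$ independent of $\lambda$. The map $\lambda\mapsto\phi_\lambda(*)$ is a quasi-isometry, and we obtain a homomorphism $r\colon H\to\operatorname{QI}(\Gamma)$. The group $\Gamma^+$ embeds in $\operatorname{QI}(\Gamma)$, since it acts faithfully on $\Delta$.

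For each $\lambda$, choose $\gamma\in\Gamma^+$ such that $\gamma^{-1}\phi_\lambda$ moves $*$ by a uniformly bounded amount. By Lemma 7.1 and Observations 1.2 and 10.1, these maps represent finitely many classes. Hence $H_0:=r^{-1}(\Gamma^+)$ has finite index in $H$.

For $\lambda\in H_0$, the $L$-quasi-isometry $r(\lambda)^{-1}\phi_\lambda$ has trivial class. The factors of its product map are therefore trivial at infinity. By Observation 3.2, it is uniformly close to the identity. So the homomorphism $r\colon H_0\to\Gamma^+$ is a quasi-isometry, and it has finite kernel and image of finite index. Finally, $\Gamma^+$ and $\Gamma$ have isomorphic subgroups of finite index. ∎

*Proof of Corollary B.* Here $\Delta=\mathbb P^1(K)$ and $\bar G^+=\mathrm{PSL}_2(K)$. By Corollary 8.2 and Observation 10.1, $\operatorname{QI}(\Gamma)$ embeds in the normalizer of $\mathrm{PSL}_2(K)$ in $\operatorname{Sym}(\Delta)$. By the theorem of Schreier and van der Waerden on automorphisms of $\mathrm{PSL}_2$, this normalizer is $\mathrm{PGL}_2(K)\rtimes\operatorname{Aut}(K)$.

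By Lemma 7.2, the field automorphism belonging to $f$ carries the $v$-adic topology to the $\pi v$-adic one. So it preserves $S$. Conversely, each element of $\mathrm{PGL}_2(K)\rtimes\operatorname{Aut}(K,S)$ commensurates $\Gamma$, and the resulting quasi-isometry induces its natural action on $\Delta$. ∎
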